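\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}

\title[Convergence of quasi-normal mode expansions]%
{Convergence of quasi-normal mode expansions\\
for the Kerr--de Sitter black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every rotating subextremal Kerr--de Sitter black
hole, a linear wave with smooth compactly supported data equals the
sum of its quasi-normal mode series after a finite time, up to both
horizons. The modes are summed in finite clusters which do not depend
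on the data. Some such grouping is necessary: for generic data the
individual terms of the series are unbounded at every time.
\end{abstract}

\maketitle

The ringdown of a black hole is modeled as a sum of quasi-normal
modes. For black holes with positive cosmological constant, this
model has been justified in an asymptotic sense. S\'a Barreto and
Zworski~\cite{sbz} described the modes of Schwarzschild--de Sitter,
and Bony and H\"afner~\cite{bh} expanded waves in terms of them.
Dyatlov defined the modes of Kerr--de Sitter and, for slow rotation,
proved exponential decay~\cite{dy} and an expansion with an error of
any prescribed exponential order~\cite{dy2}. Vasy~\cite{v} and
Petersen--Vasy~\cite{pv} obtained expansions with an exponentially
decaying error for fast rotation, and Hintz~\cite{h} proved mode
stability in the whole subextremal range. None of these results says
whether the series over \emph{all} modes converges, or whether its sum
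is the wave.

This question goes back to Leaver~\cite{l} and Andersson~\cite{an}.
Beyer~\cite{be} answered it for the one-dimensional P\"oschl--Teller
potential. Sums over overtones have been studied by asymptotic and
numerical methods in~\cite{acw} for Schwarzschild--de Sitter, and
in~\cite{aw,ckb,o} for Kerr. With rotation, however, the problem does
not split into one-dimensional problems. The angular operator depends
on the frequency $\omega$ and is not self-adjoint, and its eigenvalues
are exchanged at branch points; see~\cite{bcc,dk}.

In this paper we prove convergence for the full wave equation on
Kerr--de Sitter, at every nonzero subextremal rotation speed. To our
knowledge this is the first such theorem for a rotating vacuum black
hole in four dimensions.

Let $M=(r_-,r_+)\times\mathbb S^2$ be the region between the event
horizon and the cosmological horizon. Fix a compact interval
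$K\subset(r_-,r_+)$ and consider the problem
\begin{equation}\label{e:ivp}
\Box_gu=0,\quad (u,\partial_tu)|_{t=0}=(f_0,f_1),\quad
f_j\in C^\infty(M),\ \supp f_j\subset K\times\mathbb S^2.
\end{equation}
Denote by $u_k$ the component of $u$ with angular momentum
$k\in\mathbb Z$ about the axis. A \textbf{mode} of angular momentum
$k$ is a pair $q=(\omega,\lambda)$, consisting of a frequency and a
separation constant, at which both the radial and the angular
resolvent have a pole. These pairs form a discrete set $\mathcal Q_k$.
Each of them contributes a residue
$$
u_q(t^*)=e^{-i\omega t^*}\sum_{j=0}^{J_q}(t^*)^jv_{q,j},
$$
which solves the wave equation. Here $t^*$ is a time coordinate regular
at both future horizons. The precise definitions are in Section~1.

\begin{theo}\label{t:k}
Assume that the black hole is subextremal and $a\neq0$. Then there
exists $T$, depending only on the black hole and on $K$, with the
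following property. Each $\mathcal Q_k$ can be partitioned into finite
\textbf{clusters} $\mathcal C$, with
$\max_{\mathcal C}\langle\omega\rangle\leq
C_k\min_{\mathcal C}\langle\omega\rangle$, such that every solution
to~\eqref{e:ivp} satisfies
$$
u_k(t^*)=\sum_{\mathcal C}u_{\mathcal C}(t^*),\qquad
u_{\mathcal C}=\sum_{q\in\mathcal C}u_q,\qquad t^*\geq T.
$$
The series converges absolutely in $L^2(M)$. For integers $N\geq10$
and $R\geq1$ we have, locally uniformly in $t^*\geq T$,
\begin{equation}\label{e:tail}
\sum_{\mathcal C\subset\{|\omega|\geq R\}}\|u_{\mathcal C}(t^*)\|_{L^2(M)}
\leq C_{k,N}R^{9-N}\big(\|f_0\|_{H^{N+1}}+\|f_1\|_{H^N}\big).
\end{equation}
\end{theo}

There is no cutoff or weight at the horizons. Since $T$ does not
depend on $k$, the angular momenta can be combined:

\begin{theo}\label{t:all}
Under the same assumptions, there is an increasing sequence of finite
sets $\mathcal Q^{(n)}$ exhausting $\bigsqcup_k\mathcal Q_k$ such that
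every solution to~\eqref{e:ivp} satisfies
$$
u(t^*)=\lim_{n\to\infty}\sum_{q\in\mathcal Q^{(n)}}u_q(t^*)
\quad\text{in }L^2(M),
$$
locally uniformly in $t^*\geq T$.
\end{theo}

The modes cannot be summed one at a time, in any order and however
long one waits. Let $r_0$ be the radius of the trapped null geodesics
with zero axial angular momentum.

\begin{theo}\label{t:div}
Assume in addition that $r_0$ lies in the interior of $K$. Then for a
residual set of data in~\eqref{e:ivp}, we have
$\sup_{q\in\mathcal Q_k}\|u_q(t^*)\|_{L^2(M)}=\infty$
for every $k\in\mathbb Z$ and every $t^*\in\mathbb R$.
\end{theo}

\noindent\textbf{Outline of the proof.}
Following~\cite{dy}, we write the resolvent as an integral over
$\lambda$ of the product of the radial and angular resolvents. The
modes are then residues in two complex variables. We define a
neighborhood $\mathcal B\subset\mathbb C^2$ of the set where both
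resolvents are larger than $\langle\omega\rangle e^{L|\Imag\omega|}$.
A cluster is the set of modes in one component of $\mathcal B$.
In Section~1 we reduce Theorems~\ref{t:k} and~\ref{t:all} to a bound on
the size of these components. This way of grouping residues comes from
the theory of mean periodic functions of Schwartz~\cite{s} and
Berenstein--Taylor~\cite{bt}. Section~2 lists some standard tools.

The bound on the components rests on the following fact: at high
frequency, \emph{the angular eigenvalues branch only where the radial
equation has no resonances}. In Section~3 we find an explicit radial
resonance free region which comes arbitrarily close in angle to the
imaginary axis. We use the description of resonances by the monodromy
around both horizons, known in the physics
literature~\cite{mn,nmlc}, and estimate this monodromy along a loop
through $r=\pm ia$. In Section~4 we show that outside this region every
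angular eigenvalue carries an integer label, which extends the index
of a spherical harmonic. The label is constant on components of
$\mathcal B$. It is comparable to $|\omega|$ except in one direction,
where Cartan's minimum modulus theorem applies. This gives the
required bound in Section~5.

Theorem~\ref{t:div} is proved in Section~6. Its mechanism, the growth of
residues at a barrier top, was analysed for Schr\"odinger operators by
Bony, Fujii\'e, Ramond, and Zerzeri~\cite{bfrz}.

\noindent\textbf{Remark.}
We do not determine the smallest possible $T$. The cases $a=0$ and
$\Lambda=0$ are not treated. Neither is the Klein--Gordon equation, as
Section~3 uses that the radial equation has trivial monodromy at
$r=\infty$. Mode stability is not used.

\section{Separation of variables and summation of residues}

Let $\Lambda>0$ be the cosmological constant and $M_0>0$ the mass. We
may assume that $a>0$. Put
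$$
\Delta_r=(r^2+a^2)\Big(1-\frac{\Lambda r^2}3\Big)-2M_0r,\quad
\Delta_\theta=1+\alpha\cos^2\theta,\quad
\alpha=\frac{\Lambda a^2}3,\quad b=1+\alpha .
$$
The black hole is \textbf{subextremal} if $\Delta_r$ has four real
roots $r_1<r_2<r_3<r_4$. We put $r_-=r_3$, $r_+=r_4$, and
$$
A_\pm=\mp\Delta_r'(r_\pm),\qquad F(r)=(r^2+a^2)^2/\Delta_r .
$$

\begin{prop}\label{l:roots}
We have $\alpha<1$ and $r_2>0$. Write
$\Delta_r=(r-r_2)(r-r_3)p(r)$ and $p_0=p(0)$. Then $p$ is positive and
decreasing on $[0,r_4)$, and
\begin{equation}\label{e:roots}
p_0<1,\qquad r_2+r_3\geq2ap_0^{-1/2},\qquad M_0\geq ap_0^{1/2}.
\end{equation}
On $(r_-,r_+)$ the function $F$ has a single critical point $r_0$. It
is a nondegenerate minimum, and $\zeta_*=F(r_0)/a^2>2$.
\end{prop}
\begin{proof}
The roots sum to zero and their squares sum to $6(1-\alpha)/\Lambda$.
Thus $\alpha<1$, and three roots are positive by Descartes' rule.
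We have $p(r)=p_0-\Lambda r(r+r_2+r_3)/3$. Comparing coefficients gives
$$
a^2=p_0r_2r_3,\qquad 2M_0\geq p_0(r_2+r_3),\qquad
1-\alpha=p_0+\Lambda(r_2^2+r_2r_3+r_3^2)/3,
$$
and~\eqref{e:roots} follows. The real critical points of $F$ are the
roots of the cubic $4r\Delta_r-(r^2+a^2)\Delta_r'$. Each of the three
intervals $(r_j,r_{j+1})$ contains one, so these are simple and there
are no others. Finally $F>r^2+a^2$ on $(r_-,r_+)$, and
$r_-^2>r_2r_3>a^2$.
\end{proof}

From now on $k$ is fixed. \emph{Constants denoted by $C$ do not depend on
$k$. The constants $C_k$ and those implicit in $O(\cdot)$ may depend on
$k$.}

Let $\rho^2=r^2+a^2\cos^2\theta$. On functions proportional to
$e^{-i\omega t+ik\varphi}$ in Boyer--Lindquist coordinates,
$\rho^2\Box_g$ acts as $P_r+P_\theta$ \cite[Section~1]{dy}, where
\begin{gather*}
P_r=-\partial_r\Delta_r\partial_r-\frac{H^2}{\Delta_r},\qquad
H(r)=b\big((r^2+a^2)\omega-ak\big),\\
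P_\theta=-\frac1{\sin\theta}\partial_\theta\Delta_\theta\sin\theta\,\partial_\theta
+\frac{(cy-k)^2}{y},\qquad
y=\frac{\sin^2\theta}{\Delta_\theta},\quad c=ab\omega-\alpha k .
\end{gather*}
Note that $0\leq y\leq1$. For large $\omega$ we will use the parameter
$$
\zeta=(\lambda+2ck)/c^2 .
$$
The coordinates
$$
t^*=t+\sum_\pm\frac{b(r_\pm^2+a^2)}{A_\pm}\log|r-r_\pm|,\qquad
\varphi^*=\varphi+\sum_\pm\frac{ab}{A_\pm}\log|r-r_\pm|
$$
are regular at the future horizons, and solutions to~\eqref{e:ivp} are
smooth in them up to $r=r_\pm$. The space $L^2(M)$ is defined by the
measure $\sin\theta\,dr\,d\theta\,d\varphi^*$. We have
$$
e^{-i\omega t+ik\varphi}=E(r)e^{-i\omega t^*+ik\varphi^*},\qquad
E(r)=\prod_\pm|r-r_\pm|^{i\omega_\pm/A_\pm},\quad\omega_\pm=H(r_\pm).
$$
A function $v$ is \textbf{outgoing} at $r_\pm$ if $Ev$ is smooth there.

Let $R_\theta=(P_\theta-\lambda)^{-1}$. We use the following results
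of~\cite{dy}, none of which requires $a$ to be small.
\begin{itemize}
\item[(i)] The operator $P_r+\lambda$ has a right inverse $R_r$ on
compactly supported functions, meromorphic in $(\omega,\lambda)$, whose
range is outgoing. At a pole there is a nonzero outgoing solution to
$(P_r+\lambda)v=0$ \cite[Proposition~3.2 and Section~4]{dy}.
\item[(ii)] For every interval $K_r\Subset(r_-,r_+)$ there are $\psi,C>0$ and
neighborhoods $K_\pm$ of $r_\pm$ in $[r_-,r_+]$ with the following
property. If $|\arg\lambda|\leq\psi$,
$|\lambda|\geq C(1+|\omega|^2+k^2)$, and $\supp f\subset K_r$, then the
$L^2(K_r)$ norm of $R_rf$ and the suprema of
$\big||r-r_\pm|^{i\omega_\pm/A_\pm}R_rf\big|$ on $K_\pm$ are at most
$C\|f\|_{L^2}/|\lambda|$ \cite[Proposition~3.2]{dy}.
\item[(iii)] The set $\mathcal Q_k$ of common poles of $R_r$ and
$R_\theta$ is discrete. The operator
$$
R_g(\omega)=\frac1{2\pi i}\int R_r\otimes R_\theta\,d\lambda
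$$
is a meromorphic right inverse to $P_r+P_\theta$ with outgoing range.
The contour goes clockwise around the poles of $R_\theta$, leaves out
those of $R_r$, and ends along $\arg\lambda=\pm\psi$
\cite[Theorems~1 and~3, Proposition~2.3]{dy}.
\end{itemize}

Let $q=(\omega_q,\lambda_q)\in\mathcal Q_k$. For $\omega$ near
$\omega_q$, define $R^q(\omega)$ by the same integral, taken around
only those poles of $R_\theta$ which are near $\lambda_q$. It is
meromorphic by the proof of~\cite[Proposition~2.3]{dy}. Take a smooth
function $\chi(t)$ equal to $0$ for $t\leq0$ and to $1$ for
$t\geq t_0$, and put
\begin{equation}\label{e:uq}
f=\rho^2\Box_g(\chi u_k),\qquad
u_q(t^*)=-i\Res_{\omega=\omega_q}e^{-i\omega t^*}ER^q(\omega)\hat f(\omega),
\end{equation}
where $\hat f(\omega)=\int e^{i\omega t}f\,dt$. The sum of $u_q$ over the
modes of a given frequency is the usual residue of $R_g$.
On compactly supported functions $R^q(P_r+P_\theta)$ is a spectral
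projector of $P_\theta$, holomorphic in $\omega$. Hence $u_q$ does not
depend on $\chi$, and one may even take the Heaviside function.

We fix a small $t_0\leq1$ and enlarge $K$ slightly, keeping the original
support condition on the data, so that $f$ is supported over $K$. Then
\begin{equation}\label{e:fhat}
\|\hat f(\omega)\|_{L^2}\leq C_{k,N}\langle\omega\rangle^{-N}e^{|\Imag\omega|}
\big(\|f_0\|_{H^{N+1}}+\|f_1\|_{H^N}\big).
\end{equation}
Define
\begin{gather*}
\widetilde R_r=ER_r:L^2(K)\to L^2(r_-,r_+),\\
\mathcal N(\omega)=\{\lambda_0+y_0c^2-2ck\mid\lambda_0\geq0,\ 0\leq y_0\leq1\}.
\end{gather*}

\begin{prop}\label{l:basic}
There are $\psi,\sigma_0>0$ independent of $k$, and a function
$\mathcal R(\omega)=C|\omega|^2+C_k$, such that:

1. $\|R_\theta\|\leq1/\dist(\lambda,\mathcal N(\omega))$. In particular,
$\|R_\theta\|\leq C/|\lambda|$ for $|\lambda|\geq\mathcal R(\omega)$,
$|\arg\lambda|\geq\psi/3$.

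2. $\|\widetilde R_r\|\leq Ce^{C|\Imag\omega|}/|\lambda|$ for
$|\lambda|\geq\mathcal R(\omega)$, $|\arg\lambda|\leq\psi$.

3. Let $\Imag\omega>0$ and $|\omega|\geq C_k$. Assume that
$\dist(\lambda,\mathcal N(\omega))\leq|\omega|\Imag\omega/C$, or that
$\lambda\in\mathbb R$ and $\Imag\omega\leq\sigma_0$. Then
$\|\Delta_r^{-1/2}R_r\|\leq C/(|\omega|\Imag\omega)$. If
$\Imag\omega\leq\sigma_0$, the same bound holds for $\widetilde R_r$.
\end{prop}
\begin{proof}
1. The set $\mathcal N(\omega)$ contains the numerical range of $P_\theta$.

2. Apply (ii) with $K_r$ a neighborhood of $K$, and let $v=R_rf$. It
remains to bound $v$ between $K_r$ and $K_\pm$. If $\mathcal R$ is
large enough, then $\Real(\lambda-H^2/\Delta_r)\geq0$ outside $K_\pm$.
So $(\Delta_r(|v|^2)')'\geq0$ outside $K\cup K_\pm$, and the maximum
principle applies.

3. Let $v$ be outgoing and $(P_r+\lambda)v=f$. Since $v$ vanishes like
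a positive power at $r_\pm$,
$$
(f,v)=\int\Delta_r|v'|^2+(\lambda-H^2/\Delta_r)|v|^2\,dr .
$$
For $\lambda\in\mathcal N(\omega)$ we have
$\lambda-H^2/\Delta_r=\lambda_0-b^2\omega^2(F-a^2y_0)+\omega g_1+g_0$,
where $g_j=O(1/\Delta_r)$ are real. Also $F-a^2\geq1/(C\Delta_r)$. Hence
\begin{equation}\label{e:pairing}
-\Imag\big(\bar\omega(f,v)\big)\geq
C^{-1}|\omega|^2\Imag\omega\,\|\Delta_r^{-1/2}v\|^2 .
\end{equation}
This persists if $\lambda$ is moved by a small multiple of
$|\omega|\Imag\omega$. For real $\lambda$, take $\Imag(f,v)$ instead:
$\Imag H^2$ has a constant sign and modulus at least
$|\omega|\Imag\omega/C$. Finally, $|E|^2\leq C/\Delta_r$ for
$0<\Imag\omega\leq\sigma_0$ if $\sigma_0$ is small.
\end{proof}

By this proposition, only finitely many modes have $\Imag\omega>0$. Fix
$0<\sigma_1<\sigma_2<\sigma_0$ such that no mode has
$\Imag\omega\in[\sigma_1,\sigma_2]$. We claim that for
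$\sigma\in[\sigma_1,\sigma_2]$ and $t^*\geq C$,
\begin{equation}\label{e:laplace}
u_k(t^*)=\sum_{\Imag\omega_q>\sigma_2}u_q(t^*)
+\frac1{2\pi}\int_{\Imag\omega=\sigma}e^{-i\omega t^*}ER_g(\omega)\hat f(\omega)\,d\omega .
\end{equation}
Indeed, the coefficient of $\partial_t^2$ in $\rho^2\Box_g$ is
$G=b^2(F-a^2y)$, which is comparable to $1/\Delta_r$. For fixed $k$ the
energy
$$
\int_M G(|\partial_tu_k|^2+|u_k|^2)+\Delta_r|\partial_ru_k|^2+|\nabla_{\mathbb S^2}u_k|^2
$$
therefore grows at most exponentially in $t$. For large $\Imag\omega$,
both $\widehat{\chi u_k}$ and $R_g\hat f$ are finite energy solutions to
$(P_r+P_\theta)v=\hat f$. They coincide by the
computation~\eqref{e:pairing}, carried out on $M$. Now invert the
Fourier transform and move the line of integration down. This is
allowed since Proposition~\ref{l:basic} bounds $R_g$ polynomially in
horizontal strips above $\Imag\omega=\sigma_1$. As $t\geq t^*-C$, we
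get~\eqref{e:laplace}.

We now define the clusters. Put
$$
w(\omega)=w_0\langle\omega\rangle e^{L|\Imag\omega|},
$$
where $L$ is large and $w_0$ is large depending on $k$ and $L$. Let
$Z_r\subset\mathbb C^2$ be the set where $\widetilde R_r$ has a pole or has
norm at least $w$, and define $Z_\theta$ similarly using $R_\theta$.
Let $d_r,d_\theta$ be the distances to these closed sets, and
$$
d=d_r+d_\theta,\qquad
\mathcal B=\{(\omega,\lambda)\mid\Imag\omega<\sigma_2,\ wd<3\}.
$$
By Proposition~\ref{l:basic}, the points of $\mathcal B$, as well as
their nearest points in $Z_r$ and $Z_\theta$, satisfy
$|\lambda|\leq2\mathcal R(\omega)$ and
$\dist(\lambda,\mathcal N(\omega))\leq1$. For large $|\omega|$ all
these points thus lie in
$$
\mathcal W=\{|\omega|\geq C_k,\ \Imag\omega\leq\sigma_0,\ |\zeta|\leq Z,\
\dist(\lambda,\mathcal N(\omega))\leq1\},
$$
where $Z>2\zeta_*$ is independent of $k$ and $L$. Moreover
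$\mathcal B\subset\{\Imag\omega<\sigma_1\}$. For large $|\omega|$ this
follows from part~3 of Proposition~\ref{l:basic}. For bounded $\omega$
it follows by compactness, once $w_0$ is large.

The main work, done in Sections~3--5, is the proof of

\begin{prop}\label{l:main}
There exists $L$ independent of $k$ such that each connected component
$\mathcal E$ of $\mathcal B$ satisfies
$\sup_{\mathcal E}\langle\omega\rangle\leq C_k\inf_{\mathcal E}\langle\omega\rangle$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:k}]
The clusters are the nonempty sets $\mathcal E\cap\mathcal Q_k$,
together with the single modes having $\Imag\omega>\sigma_2$. They are
finite since each $\mathcal E$ is bounded.

Fix a smooth nonincreasing function $\Theta$ equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$. We construct a locally
Lipschitz function $\chi_1$ on
$\{\Imag\omega<\sigma_2\}\setminus\mathcal Q_k$ which equals $1$ near
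the poles of $R_\theta$ and $0$ near the poles of $R_r$. It is the
convex combination of
\begin{itemize}
\item $\Theta(2|\arg\lambda|/\psi)$, with weight $1-\Theta(|\lambda|/2\mathcal R(\omega))$;
\item $\Theta(3d'_\theta/(d'_r+d'_\theta))$, with weight $\Theta(2wd)$,
where $d'_r,d'_\theta$ are the distances to the poles of $R_r,R_\theta$;
\item $\Theta(3d_\theta/d)$, with the remaining weight.
\end{itemize}
On $\{wd\geq1\}$, the gradient of $\chi_1$ is $O(w)$ and vanishes on
$Z_r\cup Z_\theta$. Using Proposition~\ref{l:basic} for large
$\lambda$, we get
\begin{equation}\label{e:chi1}
|\nabla\chi_1|\,\|\widetilde R_r\otimes R_\theta\|
\leq C_kw^3\big(1+|\lambda|/\mathcal R(\omega)\big)^{-3}
\quad\text{a.e. on }\{wd\geq1\}.
\end{equation}
For a locally Lipschitz function $\chi_2$ which is constant near each
mode, put
$$
I(\chi_2)=\frac i{\pi^2}\int_{\Imag\omega<\sigma_2}
(\partial_{\bar\omega}\chi_2\,\partial_{\bar\lambda}\chi_1
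-\partial_{\bar\lambda}\chi_2\,\partial_{\bar\omega}\chi_1)\,
e^{-i\omega t^*}(\widetilde R_r\otimes R_\theta)\hat f(\omega),
$$
with respect to Lebesgue measure on $\mathbb C^2$. The resolvents are
holomorphic near the support of $\nabla\chi_1$, away from
$\mathcal Q_k$. Integration by parts, after mollification, therefore
shows that $I(\chi_2)=0$ if $\chi_2$ is compactly supported in
$\{\Imag\omega<\sigma_2\}\setminus\mathcal Q_k$.

Next, let $\chi_2=\chi_3(\omega)\chi_4(\lambda)$ be a small bump equal
to $1$ near a mode $q$. Take $\chi_5(\lambda)$ equal to $1$ near
$\lambda_q$ and supported in $\{\chi_4=1\}$. If $\supp\chi_3$ is small
enough, then $(1-\chi_5)\chi_1$ vanishes near all poles in
$\supp\chi_2$. Another integration by parts lets us replace $\chi_1$
by $\chi_5\chi_1$. The Cauchy--Pompeiu formula, first in $\lambda$ and
then in $\omega$, gives
$$
I(\chi_2)=\frac i\pi\int_{\mathbb C}\partial_{\bar\omega}\chi_3\,
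e^{-i\omega t^*}ER^q(\omega)\hat f(\omega)=u_q(t^*).
$$
It follows that the compactly supported function
$\chi_{\mathcal E}=1_{\mathcal E}\Theta(wd)$ satisfies
$I(\chi_{\mathcal E})=\sum_{q\in\mathcal E}u_q(t^*)$. In the same way,
if $\chi_0(\Imag\omega)$ decreases from $1$ to $0$ inside
$(\sigma_1,\sigma_2)$, then $I(\chi_0)$ is the integral term
in~\eqref{e:laplace}.

The gradients of $\chi_0$ and $\chi_{\mathcal E}$ are $O(w)$ and
vanish on $\{wd<1\}$. Integrate~\eqref{e:chi1} in $\lambda$ and
use~\eqref{e:fhat}. The sum of the norms of all the integrands is then
bounded by the norm of the data times
$$
C_{k,N}\langle\omega\rangle^{8-N}e^{(4L+1)|\Imag\omega|+t^*\Imag\omega}.
$$
For $t^*\geq4L+2$, the integral of this over
$\{\langle\omega\rangle\geq R/C_k,\ \Imag\omega<\sigma_2\}$ is
$O(R^{9-N})$. With Proposition~\ref{l:main}, this gives absolute
convergence and~\eqref{e:tail}.

Finally, $\chi_0-\sum\chi_{\mathcal E}$ vanishes on $\{wd\leq1\}$.
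Cutting it off at infinity and using the same bounds, we get
$I(\chi_0)=\sum I(\chi_{\mathcal E})$. The theorem follows with
$T=\max(4L+2,C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
Choose $R_n\uparrow\infty$ so that $C_{k,10}/R_n\leq n^{-2}$
in~\eqref{e:tail} for $|k|\leq n$ and $t^*\in[T,T+n]$. Let
$\mathcal Q^{(n)}$ be the union of the clusters with $|k|\leq n$ which
meet $\{|\omega|<R_n\}$. The sum over $\mathcal Q^{(n)}$ differs from
$\sum_{|k|\leq n}u_k$ by at most $3/n$ times the norm of the data, and
$\sum_{|k|\leq n}u_k\to u$.
\end{proof}

\section{Preliminaries from asymptotic and complex analysis}

Square roots are principal unless stated otherwise. We first recall the
Liouville--Green approximation; see~\cite[Chapter~6, Sections~2
and~11]{ol}.

\begin{prop}\label{l:lg}
Let $Q,g$ be smooth complex functions on an interval
$J\subset\mathbb R$, with $Q\notin(-\infty,0]$. Assume that
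$$
\mathcal V=\int_J|g||Q|^{-1/2}+|Q^{-1/4}(Q^{-1/4})''|
$$
is small. Then $v''=(Q+g)v$ has solutions $v_\pm$ with
$$
Q^{1/4}v_\pm=e^{\pm\int\sqrt Q}(1+O(\mathcal V)),\qquad
(Q^{1/4}v_\pm)'=\pm\sqrt Q\,e^{\pm\int\sqrt Q}(1+O(\mathcal V)).
$$
\end{prop}

In the presence of turning points we only need an upper bound.

\begin{prop}\label{l:growth}
Let $N_j\to\infty$, and let $Q_j\to Q$ uniformly on a compact interval,
where $Q$ is smooth with finitely many zeroes. Then the transfer matrix
of $v''=N_j^2Q_jv$ has norm at most
$\exp(N_j\int|\Real\sqrt Q|+o(N_j))$.
\end{prop}
\begin{proof}
Write the equation as a system for $(v,v'/N_j)$. Near the zeroes of $Q$
apply Gronwall's inequality directly, and elsewhere apply it after
diagonalizing the limiting system. Then shrink the neighborhoods of the
zeroes.
\end{proof}

\begin{prop}\label{l:complex}
1. Let $v$ be plurisubharmonic in the unit bidisc and $A\geq0$. If
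$v\leq A+B$ everywhere and $v\leq B$ at real points, then
$v\leq B+CA(|\Imag z_1|+|\Imag z_2|)$ for $|z_1|,|z_2|\leq1/2$.

2. Let $X$ be a compact subset of a domain $U\subset\mathbb C$ and
$z_0\in U$. There is $C$ such that if $g$ is holomorphic in $U$,
$|g|\leq e^A$, and $|g(z_0)|\geq1$, then $|g|\geq e^{-CA}$ on $X$
outside a union of discs of total diameter $1/2$.
\end{prop}

Part~1 is the two constants theorem for a half-disc, applied in each
variable. We use it as in the semiclassical maximum principle of Tang
and Zworski~\cite{tz}. Part~2 is Cartan's
estimate~\cite[Lecture~11]{le}, applied along a chain of discs.

\section{The radial equation}

We identify solutions to $(P_r+\lambda)v=0$ with their Cauchy data
$(v,\Delta_rv')$ at $r_0$. Let $\mathcal M_\pm\in SL_2(\mathbb C)$ be
the counterclockwise monodromy around $r_\pm$. A solution $v_\pm$ outgoing
at $r_\pm$ is an eigenvector of $\mathcal M_\pm$ with eigenvalue
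$\mu_\pm=e^{2\pi\omega_\pm/A_\pm}$. Define the entire function
\begin{equation}\label{e:dr}
\mathcal D_r=\tr(\mathcal M_+\mathcal M_-)-\mu_+\mu_--(\mu_+\mu_-)^{-1}
=\tr\big((\mathcal M_+-\mu_+)(\mathcal M_--\mu_-^{-1})\big).
\end{equation}

\begin{prop}\label{l:dr}
For $|\zeta|\leq2Z$ and $|\omega|\geq C_k$ we have
$|\mathcal D_r|+\|\mathcal D_r\widetilde R_r\|\leq e^{C|\omega|}$.
\end{prop}
\begin{proof}
Transfer matrices along fixed compact paths avoiding the $r_j$ have
norm at most $e^{C|\omega|}$. This bounds $\mathcal D_r$. For the second
term, by density we may assume that $\mu_\pm^2\neq1$ and that $R_r$ has no
pole. Normalize $v_\pm$ to have unit Cauchy data and let $W$ be their
Wronskian. The function $Ev_\pm$ is holomorphic near $r_\pm$, so the
maximum principle bounds it there by $e^{C|\omega|}$. The formula for
Green's function now gives
\begin{equation}\label{e:green}
\|\widetilde R_r\|\leq e^{C|\omega|}/|W| .
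\end{equation}
In the last expression in~\eqref{e:dr}, the second factor has range
$\mathbb Cv_-$ and the first one annihilates $v_+$. Thus
$|\mathcal D_r|\leq e^{C|\omega|}|W|$.
\end{proof}

The next proposition gives the resonance free region. Its numerical
constants matter, since they will be compared with those of the angular
equation.

\begin{prop}\label{l:free}
Put $\delta=(|\lambda|+2|c|)/|c|^2$. If $|\omega|\geq C_k$,
$\delta\leq5/2$, and
\begin{equation}\label{e:free}
8\pi|\Real c|\geq\delta|c|\big(\log(1/\delta)+8.5\big)+C_k,
\end{equation}
then $|\mathcal D_r|\geq1$.
\end{prop}
\begin{proof}
We show that $\tr(\mathcal M_+\mathcal M_-)$ is much smaller than the larger of
$|\mu_+\mu_-|^{\pm1}$.

\smallskip
1. \emph{The point at infinity.} In the variable $z=1/r$ the equation is
$$
z^2\partial_z(z^{-2}\widehat\Delta\,\partial_zv)+(H^2/\Delta_r-\lambda)v=0,\qquad
\widehat\Delta=z^4\Delta_r .
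$$
Its exponents at $z=0$ are $0$ and $3$. Both $\widehat\Delta$ and
$H^2/\Delta_r$ are holomorphic and even modulo $z^3$. The series
starting with $1$ therefore has no linear term, and the obstruction to
finding its cubic term vanishes. So all solutions are holomorphic at
infinity, and we may deform loops across this point.

\smallskip
2. \emph{The loop.} Let $r_*$ be a primitive of
$(r^2+a^2)/\Delta_r=\sum_j\varrho_j/(r-r_j)$. Since
$\sum\varrho_j=0$, the function $\Real r_*$ is single-valued and harmonic on the
Riemann sphere minus the roots. It is invariant under conjugation, and
its only critical points are the saddles $\pm ia$. On each of the four
arcs into which the roots divide $\mathbb R\cup\{\infty\}$, it is
monotone and takes every real value.

The coordinate $\xi=(r-ia)/(r+ia)$ maps the upper half-plane to the
unit disc. Four branches of the level set
$\{\Real r_*=\Real r_*(ia)\}$ leave $\xi=0$. By the maximum principle
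they cannot close up inside the disc. So they end on the unit circle,
one on each of the four arcs. We claim that
\begin{equation}\label{e:branches}
\begin{gathered}
|\xi|\text{ is monotone on each branch, and}\\
\text{the total variation of }\arg\xi\text{ on all four branches is at most }\pi.
\end{gathered}
\end{equation}

The polynomial $\widetilde\Delta=(1-\xi)^4\Delta_r$ has four roots on the
unit circle, and $|\widetilde\Delta(0)|=2M_0a$. The function
$Y=(\xi\,dr_*/d\xi)^{-1}$ is a constant multiple of
$\xi^{-2}\widetilde\Delta$, and it is imaginary on the unit circle.

On a circle $|\xi|=\mathrm{const}<1$, the critical points of $\Real r_*$
are the zeroes of $\Imag Y$, a trigonometric polynomial of degree~2.
So $\Real r_*$ takes each value at most four times there. Each branch
thus meets the circle exactly once.

On a diameter $\xi=se^{i\phi}$, the nonzero critical points are the
roots of the real polynomial $s^2\Real Y(se^{i\phi})$. For all but
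finitely many $\phi$ it has degree~4. It vanishes at $s=\pm1$ and its
roots are invariant under $s\mapsto1/s$. So at most one root has
$0<|s|<1$. By Rolle's theorem the diameter meets the level set in at
most one point other than $0$. Integrating over $\phi\in(0,\pi)$
proves~\eqref{e:branches}.

Together with their conjugates, the branches form four curves from $-ia$
to $ia$. Call them $\gamma_{12},\gamma_{23},\gamma_{34},\gamma_{41}$
according to the roots between which they pass. They avoid infinity,
since
$$
\partial_s\Real r_*(is)=2M_0s(s^2-a^2)/|\Delta_r(is)|^2>0,\qquad s>a .
$$
By step~1, the monodromy along the loop
$\gamma=\gamma_{23}\cup\gamma_{41}$ has trace
$\tr(\mathcal M_+\mathcal M_-)$.

\smallskip
3. \emph{The length of the loop.} Let
$l_{ij}=\int_{\gamma_{ij}}|dr_*|$. Two adjacent curves bound a region
containing one root $r_j$, in which $\Real r_*-\Real r_*(ia)$ has a constant
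sign. On its boundary $dr_*$ is then imaginary with a constant sign, so
the two lengths add up to $2\pi|\varrho_j|$. Hence
$$
\int_\gamma|dr_*|=2\pi(|\varrho_3|+|\varrho_4|)-2l_{34},\qquad
l_{34}>2\pi(|\varrho_3|-|\varrho_2|).
$$
By Proposition~\ref{l:roots},
$$
|\varrho_3|-|\varrho_2|
=\frac1{r_3-r_2}\bigg(\frac{r_3^2+a^2}{p(r_3)}-\frac{r_2^2+a^2}{p(r_2)}\bigg)
\geq\frac{r_2+r_3}{p_0}\geq2ap_0^{-3/2}.
$$
Now $H\,dr/\Delta_r=b\omega\,dr_*+O(1)\,dr$ on $\gamma$, and
$\log|\mu_+\mu_-|=2\pi b(|\varrho_3|+|\varrho_4|)\Real\omega+O(1)$. Therefore
\begin{equation}\label{e:diag}
\int_\gamma\Big|\Real\frac{iH\,dr}{\Delta_r}\Big|
\leq\big|\log|\mu_+\mu_-|\big|-8\pi p_0^{-3/2}|\Real c|+O(1).
\end{equation}

\smallskip
4. \emph{Growth of solutions.} Put $U_\pm=\Delta_rv'\pm iHv$. Then
$$
U_\pm'=\pm\frac{iH}{\Delta_r}U_\pm+(\lambda\pm iH')v,\qquad
v'=-\frac{iH}{\Delta_r}v+\frac{U_+}{\Delta_r},\qquad
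v=\frac{U_+-U_-}{2iH}.
$$
We apply Gronwall's inequality along $\gamma$, using $\xi(\bar r)$ as
the coordinate in the lower half-plane. The terms $\pm iH/\Delta_r$
contribute~\eqref{e:diag} to the exponent. To bound the other terms, put
$\varepsilon=\sqrt\delta/8$, so that
$|c|^{-1/2}/8\leq\varepsilon\leq1/5$. On $\gamma$ we have
$$
|\lambda|+|H'|=\delta|c|^2+O(1+|c\xi|),\qquad
\frac{|dr|}{|r^2+a^2|}=\frac{|d\xi|}{2a|\xi|}.
$$

Where $|\xi|\geq\varepsilon$, use the norm $\max|U_\pm|$. Here
$H=b\omega(r^2+a^2)(1+O(|c\xi|^{-1}))$, and the contribution is at most
$$
\int\frac{|\lambda|+|H'|}{|H|}\,|dr|
=\frac{\delta|c|}2\int\frac{|d\xi|}{|\xi|}+O(1).
$$
Where $|\xi|\leq\varepsilon$, use the norm
$\max(|U_+|,\sqrt{\delta|\Delta_r|}\,|cv|)$. The two norms are uniformly
equivalent at $|\xi|=\varepsilon$. Since
$|\widetilde\Delta|\geq2M_0a(1-|\xi|)^4$, the contribution is now at most
$O(1)$ plus
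$$
\sqrt\delta\,|c|\int\frac{|dr|}{\sqrt{|\Delta_r|}}
\leq\sqrt\delta\,|c|\sqrt{\frac{2a}{M_0}}\int\frac{|d\xi|}{(1-|\xi|)^2}
\leq2.3\,p_0^{-1/4}\sqrt\delta\,|c|\int|d\xi| .
$$

The loop consists of two branches and their conjugates.
By~\eqref{e:branches}, the integral of $|d\xi/\xi|$ over the first
region is at most $4\log(1/\varepsilon)+\phi_1$, and that of $|d\xi|$
over the second is at most $\varepsilon(4+\phi_2)$, where
$\phi_1+\phi_2\leq2\pi$. The two contributions add up to at most
$$
p_0^{-1/4}\delta|c|\big(\log(64/\delta)+\pi+1.15\big)+O(1).
$$
We have $\log64+\pi+1.15<8.5$ and $p_0<1$. So~\eqref{e:free}
and~\eqref{e:diag} give
$|\tr(\mathcal M_+\mathcal M_-)|\leq\frac14\max|\mu_+\mu_-|^{\pm1}$.
By~\eqref{e:free} this maximum is large, which finishes the proof.
\end{proof}

Near the real axis we need a bound with $|\Imag\omega|$ in the exponent.
Note that
\begin{equation}\label{e:imlambda}
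|\Imag\lambda|\leq C|\omega||\Imag\omega|+1\quad\text{on }\mathcal W.
\end{equation}
Here and below we use that complex conjugation takes the parameters
$(\omega,\lambda,k)$ to $(-\bar\omega,\bar\lambda,-k)$.

\begin{prop}\label{l:radreal}
For each $\varepsilon>0$ there is $\kappa>0$ independent of $k$ such that
$\|\widetilde R_r\|\leq Ce^{C|\Imag\omega|}$ at all points of $\mathcal W$ with
$|\Imag\omega|\leq3\kappa|\omega|$ and $|\zeta-\zeta_*|\geq\varepsilon$.
\end{prop}
\begin{proof}
We may assume that $\Real\omega>0$. Normalize $r_*(r_0)=0$. The function
$\Psi=(r^2+a^2)^{1/2}v$ solves
\begin{equation}\label{e:schr}
\partial_{r_*}^2\Psi+(U-g)\Psi=0,\qquad
U=\frac{H^2}{(r^2+a^2)^2}-\frac\lambda F=b^2\omega^2V+O(\omega),
\end{equation}
where $V=1-a^2\zeta/F$ and $g$ is independent of the parameters. The
coefficients are holomorphic in
$\{|\Imag r_*|\leq\langle\Real r_*\rangle/C\}$. They converge
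exponentially at both ends, with $V\to1$ and $g\to0$.

First let $\zeta\in[0,Z]$ and $|\zeta-\zeta_*|\geq\varepsilon/2$. For real
$s$ we have $sV'(s)\geq0$, and $2V+sV'>0$ where $V\geq0$. By compactness,
$2V+sV'\geq1/C$ on $\{V\geq-1/C\}$. Uniformly in $s$,
$$
e^{2i\phi}V(e^{i\phi}s)=V+i\phi(2V+sV')+O(\phi^2).
$$
For a fixed small $\phi>0$, this stays a positive distance from
$[0,\infty)$. The same is true of
$e^{2i\phi}U(e^{i\phi}s)/|\omega|^2$, for large $|\omega|$ and
$(\omega/|\omega|,\zeta)$ in a complex neighborhood of the values
considered. This neighborhood does not depend on $k$.

On the line $r_*=e^{i\phi}s$, Proposition~\ref{l:lg} applies with
$Q=-e^{2i\phi}U$ and $\mathcal V=O(1/|\omega|)$. Each outgoing solution
decays at the corresponding end of this line. Their logarithmic
derivatives at $s=0$ are thus $\mp\sqrt Q(1+o(1))$. So
$|W|\geq1/(C|\omega|)$, and~\eqref{e:green} gives
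$\|\widetilde R_r\|\leq e^{C|\omega|}$.

For small $\kappa$ this bound holds on a bidisc centered at
$(\Real\omega+i\sigma_0,\Real\lambda)$ with radii $|\omega|/C$ and
$|\omega|^2/C$. On the real slice through the center,
$\|\widetilde R_r\|\leq1$ by part~3 of Proposition~\ref{l:basic}. It remains to
apply part~1 of Proposition~\ref{l:complex} to $\log\|\widetilde R_r\|$ and
to use~\eqref{e:imlambda}.
\end{proof}

\section{The angular equation}

Put $\nu=c\zeta/4$ and $m(y)=((1-y)(1+\alpha y))^{-1/2}$. We take the branch
with $m(0)=1$ and cuts along $(-\infty,-1/\alpha]$ and $[1,\infty)$. On a
hemisphere, $(P_\theta-\lambda)S=0$ becomes
\begin{equation}\label{e:heun}
(y\partial_y)^2S-\tfrac12bym^2\,y\partial_yS
=\tfrac14(k^2-4\nu cy+c^2y^2)m^2S .
\end{equation}
The pole is $y=0$ and the equator is $y=1$. Continuation around $y=1$
acts on solutions as the reflection $\theta\mapsto\pi-\theta$. Let
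$S_0=y^{|k|/2}(1+O(y))$ be the solution regular at the pole, and put
$$
\mathcal D_\theta=(S_0\,\partial_\theta S_0)|_{\theta=\pi/2}.
$$
Up to a constant, this is the Wronskian of $S_0$ and its reflection.
Wronskians are taken with the weight $\Delta_\theta\sin\theta$ and denoted by
$[\cdot,\cdot]$.

Let $|\zeta|\leq2Z$ and $|\omega|\geq C_k$. On $|y|\leq|c|^{-2}$,
rescaling turns~\eqref{e:heun} into a compact family of equations.
Between $y=|c|^{-2}$ and the equator, the transfer matrices and their
inverses are at most $|\omega|^{C_k}e^{C|\omega|}$ by Gronwall's
inequality. The kernel of $\mathcal D_\theta R_\theta$ is therefore at most
$e^{C|\omega|}(1+|\log y|+|\log y'|)$, and
\begin{equation}\label{e:dtheta}
|\mathcal D_\theta|+\|\mathcal D_\theta R_\theta\|\leq e^{C|\omega|}.
\end{equation}

We first consider $\zeta$ near $\zeta_*$. Put
$\Phi(\zeta)=\int_0^\pi\sqrt{(\zeta-y)/\Delta_\theta}\,d\theta$. Then
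$\Phi$ and $\Phi'$ are positive for $\zeta>1$.

\begin{prop}\label{l:angreal}
There are $\varepsilon,\kappa>0$ independent of $k$, with
$\zeta_*-4\varepsilon>2$, such that:

1. For $|\zeta-\zeta_*|<4\varepsilon$ and large $|c|$, the zeroes of
$\mathcal D_\theta$ are simple and form the holomorphic graphs
$$
c=c_j(\zeta)=\big(\pi(j+\tfrac12)+O(1/|j|)\big)/\Phi(\zeta),\qquad j\in\mathbb Z .
$$

2. If $L\geq C$, then at the points of $Z_\theta\cap\mathcal W$ with
$|\Imag\omega|\leq3\kappa|\omega|$ and $|\zeta-\zeta_*|\leq2\varepsilon$, the
distance from $c\Phi(\zeta)$ to $\pi(\mathbb Z+\frac12)$ tends to zero as
$|\omega|\to\infty$.
\end{prop}
\begin{proof}
1. Let $\mathcal T$ be the trace of the continuation
$\theta\mapsto\theta+\pi$ slightly above the real axis. Use the variable
$\int\sqrt{(\zeta-y)/\Delta_\theta}\,d\theta$ and the unknown
$v=(\Delta_\theta\sin^2\theta\,(\zeta-y))^{1/4}S$. The equation becomes
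$v''+(c^2+O(1))v=0$ on a straight segment with increment $\Phi(\zeta)$,
and the factor in front of $S$ gets multiplied by $-i$ along it. Hence
\begin{equation}\label{e:floquet}
\mathcal T=2i\cos(c\Phi)+O\big(|c|^{-1}e^{|\Imag(c\Phi)|}\big).
\end{equation}

In the $y$ plane the same path is a loop around $[0,1]$. The monodromy
around $y=1$ is a reflection and has trace zero. The monodromy around
$y=0$ has the form $S\mapsto(-1)^k(S+B[S_0,S]S_0)$. So $\mathcal T$ is a nonzero
constant times $B\mathcal D_\theta$. In the variable $c^2\zeta y$,
equation~\eqref{e:heun} converges to a form of Bessel's equation of
integer order, whose monodromy is not scalar. Thus
$B/(c^2\zeta)^{|k|}$ tends to a nonzero limit. Part~1 now follows
from~\eqref{e:floquet} and Rouch\'e's theorem.

2. By~\eqref{e:dtheta}, $\|\mathcal TR_\theta\|\leq e^{C|\omega|}$. For real
$\omega$ and $\Imag\lambda=1$ we have $\|R_\theta\|\leq1$ and
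$|\mathcal T|\leq C$. As at the end of the proof of
Proposition~\ref{l:radreal}, we get
$\|\mathcal TR_\theta\|\leq Ce^{C|\Imag\omega|}$ at the points considered. On
$Z_\theta$ this gives $\mathcal T=O(1/|\omega|)$, and we use~\eqref{e:floquet}.
\end{proof}

We now define the label. Let $\Imag c<0$ and write $c=|c|e^{-i\beta}$ with
$0<\beta<\pi$. Equation~\eqref{e:heun} has a solution
$$
S_\infty=y^{-ic/(2\sqrt\alpha)}(1+O(1/y)),\qquad y\in\mathbb C\setminus(-\infty,1],
$$
which decays at infinity and is holomorphic in the parameters. We study
it on the two rays $y=\pm s/c$, $s>0$. On both of them
\begin{equation}\label{e:argm}
-\beta<\arg m^2<\pi-\beta,
\end{equation}
and this argument tends to $0$ as $s\to0$ and to $\pi-2\beta$ as $s\to\infty$.

Let $W_\pm=[S_0,S_\infty(y\pm i0)]$, where $0<y<1$. Let $\Omega$ be the open
set of $(\omega,\lambda)$ for which $W_\pm\neq0$ and $S_\infty$ has no zeroes
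on the rays. On $\Omega$ define the holomorphic function
$$
\mathcal L=\lim_{s\to0+}\big(\log S_\infty(s/c)-\log S_\infty(-s/c)\big).
$$
Here one branch of $\log S_\infty$ is fixed near infinity in
$\mathbb C\setminus(-\infty,1]$ and continued inward along each ray. The
coefficients of the leading singularities of $S_\infty(y\pm i0)$ at $y=0$ are
proportional to $W_\pm$, so
\begin{equation}\label{e:expL}
e^{2\mathcal L}=(-1)^kW_+^2/W_-^2 .
\end{equation}

\begin{defi}\label{d:good}
A sequence of points $(\omega,\lambda)$ is \textbf{escaping} if
$$
|\omega|\to\infty,\quad\beta\to\beta_0\in(0,\pi),\quad\zeta\to\zeta_0,\quad
|\zeta_0|<2Z,\quad(1,\nu)/\langle\nu\rangle\to(h,\nu_0).
$$
The ray $\pm$ is \textbf{good} for this sequence if
\begin{itemize}
\item[(a)] $\pm\nu_0\notin[h(|k|+1)/2,\infty)$, and
\item[(b)] $(1-\zeta_0/y)m(y)^2\notin(-\infty,0]$ for all
$y\in\pm e^{i\beta_0}(0,\infty)$.
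\end{itemize}
\end{defi}

For $\zeta_0\neq0$, goodness is an open condition on $(\beta_0,\zeta_0)$.

\begin{prop}\label{l:label}
Consider an escaping sequence.

1. If the ray $-$ is good, then eventually
$|W_+^2/W_-^2-1|\leq e^{C|\omega|}|\mathcal D_\theta|$, with $C$ independent of the sequence.

2. If both rays are good, then the sequence eventually lies in $\Omega$, and
$$
\mathcal L/c\to\Xi=\pm\int_{y_*}^1\sqrt{1-\zeta_0/y}\;m(y)\,dy .
$$
The integral is over a segment, with a continuous branch of the
integrand. Here $y_*=\zeta_0$ if $\zeta_0$ and $1$ lie strictly on the same
side of the line $e^{i\beta_0}\mathbb R$, and $y_*=0$ otherwise. The limit
$\Xi$ vanishes only for $\zeta_0=1$, where it has a simple zero.
\end{prop}
\begin{proof}
We may pass to subsequences. The constant $C'$ and the $O(\cdot)$ terms may
depend on the sequence. On the ray $\pm$, use the variable $\log s$ and
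the unknown $v=((1-y)/(1+\alpha y))^{1/4}S$. Then~\eqref{e:heun} becomes
$v''=(Q+g)v$, where
\begin{equation}\label{e:Q}
Q=\tfrac14s^2(1\mp4\nu/s)m^2,\qquad g=O(\langle y\rangle^{-1}),\qquad
1\mp4\nu/s=1-\zeta/y .
\end{equation}

Suppose the ray is good. Fix a large $s_0$ and put
$s_1=s_0/\langle\nu\rangle$. We claim that for $s\geq s_1$,
$$
|\arg Q|\leq\pi-1/C',\qquad|s\mp4\nu|\geq(s+|\nu|)/C' .
$$
If $h>0$, then $4\nu/s$ is small and~\eqref{e:argm} applies. If $h=0$, then
by~(a) the argument of $1\mp4\nu/s$ stays away from $\pm\pi$. When
$\zeta_0=0$, at each $s$ one of the factors $1\mp4\nu/s$ and $m^2$ is close
to $1$. When $\zeta_0\neq0$, we use~(b) and compactness. This proves the claim.

It follows that $|Q|$ is comparable to $s(s+|\nu|)\langle y\rangle^{-2}$, and that
$Q'/Q$ and $Q''/Q$ are $O(\langle y\rangle^{-1})$. So Proposition~\ref{l:lg}
applies on $s\geq s_1$, with
$$
\mathcal V\leq C'\int_{s_1}^\infty\big(s(s+|\nu|)\big)^{-1/2}\,\frac{ds}s=O(s_0^{-1/2}).
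$$
The decaying solution $v_-$ corresponds to a multiple of $S_\infty$.

Next put $z=\langle\nu\rangle s$ and divide $S_\infty$ by its value at $z=s_0$.
It converges to a nonzero solution, rapidly decaying at infinity, of
$$
4(z\partial_z)^2S=(k^2\mp4\nu_0z+h^2z^2)S .
$$
Suppose that $S$ vanishes at some $z_1>0$, or is regular at $z_1=0$.
Integrating by parts on $(z_1,\infty)$ gives
$$
\Big(\pm\nu_0-\frac{h(|k|+1)}2\Big)\int|S|^2\,dz
=\int\Big|zS'-\frac{|k|-hz}2S\Big|^2\,\frac{dz}z\geq0,
$$
which contradicts~(a). Frobenius bases at $z=0$ converge along with the
equation. We conclude that eventually $S_\infty$ has no zeroes on the ray,
and that its Cauchy data at $s=s_1$ make an angle at least $1/C'$ with
those of $S_0$. If both rays are good, we also get
\begin{equation}\label{e:L1}
\mathcal L=\log S_\infty(s_1/c)-\log S_\infty(-s_1/c)+O(1).
\end{equation}

1. The solutions $S_\infty(y\pm i0)$ are reflections of each other, so their
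Cauchy data at the equator have the form $(e_1,\pm e_2)$. Then
$W_+^2-W_-^2=-4e_1e_2\mathcal D_\theta$. The bound on the angle and the bounds on
transfer matrices give $|W_-|\geq e^{-C|\omega|}(|e_1|+|e_2|)$.

2. On the ray $\pm$ we have
$\sqrt Q\,ds/s=\pm\frac c2\sqrt{1-\zeta/y}\,m\,dy$. Since $m$ changes sign
across $(1,\infty)$, these two forms continue each other near infinity.
By Proposition~\ref{l:lg} and~\eqref{e:L1}, $\mathcal L+O(1)$ is the
integral of this form along a path which goes out on the ray $+$,
follows a large arc through the positive axis, and returns on the ray
$-$. Collapsing the path onto the cut $[y_*,1]$ gives the formula for $\Xi$.

If $y_*=0$, the argument of the integrand varies by less than $\pi/2$, so
$\Xi\neq0$. If $y_*=\zeta_0$, then
$$
\Xi=\pm(1-\zeta_0)\int_0^1\sqrt{\frac{z}{1-z}}\,\frac{dz}{\sqrt y\sqrt{1+\alpha y}},
\qquad y=\zeta_0+z(1-\zeta_0).
$$
The argument of this integrand lies between $0$ and $-\arg\zeta_0$, and
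$|\arg\zeta_0|<\pi$. So the integral is nonzero.
\end{proof}

The next proposition is where the two equations are compared. It says
that the label can be lost only inside the region of Proposition~\ref{l:free}.

\begin{prop}\label{l:compare}
Consider an escaping sequence in $\mathcal W$. Both rays are good in each of
the following cases:

1. $|\zeta_0|>2$.

2. $|\mathcal D_r|<1$ and $|\mathcal D_\theta|\leq e^{-C_1|\omega|}$, where $C_1$ is a large
constant independent of $k$ and of the sequence.
\end{prop}
\begin{proof}
By conjugation, we may assume that $\beta\leq\pi/2$. Put
$\eta=4\nu/|c|=\zeta e^{-i\beta}$, so that $1-\zeta/y=1\mp\eta/|y|$ on the rays.
By the definition of $\mathcal W$, we have $\Real\nu_0\geq0$, and the limit of $\eta$ is
$$
\eta_0=y_0e^{-i\beta_0}+y_1e^{i\beta_0},\qquad0\leq y_0\leq1,\quad y_1\geq0 .
$$
In particular $|\arg(1+\eta_0/|y|)|\leq\beta_0$. With~\eqref{e:argm}, this
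shows that the ray $-$ is good. Suppose that the ray $+$ is not.

\smallskip
\emph{Location of the sequence.} If $\zeta_0=0$, then (a) fails. So
\begin{equation}\label{e:loc0}
\arg\eta\to0,\qquad\liminf|\nu|\geq(|k|+1)/2 .
\end{equation}
If $\zeta_0\neq0$, then (b) fails, since failure of (a) means that $\eta_0>0$.
We claim that in this case
\begin{equation}\label{e:loc1}
|\eta_0|\leq2\cos\beta_0,\qquad|\Imag\eta_0|\leq\cos\beta_0\,\Real\eta_0 .
\end{equation}
On the ray $+$, the function $m^{-2}=1-(1-\alpha)y-\alpha y^2$ has negative
imaginary part. Thus $0<\arg m^2\leq-\arg(1-y)$. If $y_1>y_0$, then
$\arg(1-\eta_0/|y|)\in(-\pi,0)$ and (b) holds. If $y_1<y_0$ and (b) fails at
$|y|=z$, then
$$
0<\arg(\bar\eta_0-z)\leq\arg(1-ze^{-i\beta_0})<\pi .
$$
Taking cotangents gives $y_0-y_1\leq2zy_0\cos\beta_0-z^2$. In all cases,
$$
0\leq y_0-y_1\leq y_0^2\cos^2\beta_0 .
$$
Since $|\eta_0|^2=(y_0-y_1)^2+4y_0y_1\cos^2\beta_0$ and
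$\Real\eta_0\geq y_0\cos\beta_0$, we get~\eqref{e:loc1}. This proves the
proposition in case~1.

In case~2 we obtain a contradiction by verifying~\eqref{e:free}. Note that
$\delta\to|\eta_0|\leq2$. If $|\eta_0|\geq e^{-4}$, then by~\eqref{e:loc1},
$$
8\pi\cos\beta_0\geq4\pi|\eta_0|>12.5|\eta_0|\geq|\eta_0|\big(\log(1/|\eta_0|)+8.5\big),
$$
and we are done. So assume that $\ell=\log(1/|\eta|)\geq4$. Then
$|c\eta|\ell=4|\nu|\ell\to\infty$. We will show that eventually
\begin{equation}\label{e:loglaw}
\cos\beta\geq|\eta|\ell/8 .
\end{equation}
This gives $8\pi\Real c\geq\pi|c\eta|\ell$, to be compared with
$\delta|c|=|4\nu-2k|+2$. If $|\nu|\to\infty$, then $\delta/|\eta|\to1$,
and~\eqref{e:free} holds because $\pi\ell-(\ell+8.5)\geq\ell/100$. If $\nu$ is
bounded, then $\delta\leq(2+o(1))|\eta|$ by~\eqref{e:loc0}, and
$\log(1/\delta)=\ell+O(1)$ with $\ell\to\infty$. Now~\eqref{e:free} holds because $\pi>2$.

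\smallskip
\emph{Proof of~\eqref{e:loglaw}.} Suppose that it fails along a subsequence.
Then $\cos\beta<e^{-4}/2$. By~\eqref{e:loc0} or~\eqref{e:loc1}, eventually
$$
|\beta-\pi/2|\leq0.01,\qquad|\arg\eta|\leq0.01,\qquad|\eta|\leq0.02 .
$$

We bound $|W_+/W_-|$, using the notation of the previous proof. Up to a
constant, it is at most the ratio of the norms of the Cauchy data of
$S_\infty$ at $\pm s_1/c$. On the ray $-$, Proposition~\ref{l:lg} applies for
$s\geq s_1$. On the ray $+$ it applies for $s\geq C'|\nu|$, with $C'$ large.
On $[s_1,C'|\nu|]$, the norm of the transfer matrix is at most
$$
\exp\Big(\int|\Real\sqrt Q|\,\frac{ds}s+o(|\nu|)+O(1)\Big).
$$
This is clear for bounded $\nu$. For $|\nu|\to\infty$, use
Proposition~\ref{l:growth} on $s\geq\epsilon|\nu|$ and Gronwall's inequality on
$s\leq\epsilon|\nu|$. The latter costs $\exp(O(\sqrt\epsilon\,|\nu|))$, and we let
$\epsilon\to0$.

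Subtract from the resulting integrals their value at $\zeta=0$, which is
$\Real c\int_0^1m\,dy\leq2\Real c$. We get
\begin{equation}\label{e:ratio}
\log|W_+/W_-|\leq2\Real c-\tfrac12|c|J+o(|\nu|)+O(1),
\end{equation}
where, with $m_\pm=m(\pm ze^{i\beta})$ and $x=\eta/z$,
$$
J=\int_0^\infty\Big(\Real m_+-\big|\Real(\sqrt{1-x}\,m_+)\big|
+\Real\big((\sqrt{1+x}-1)m_-\big)\Big)\,dz .
$$

By~\eqref{e:argm}, $|\arg m_\pm|<0.8$. For $|x|\leq1/2$ the absolute value can
therefore be dropped, and the integrand equals
$$
\Real\big((1-\sqrt{1-x})m_+\big)+\Real\big((\sqrt{1+x}-1)m_-\big).
$$
It is nonnegative for $z\geq1$, where the factors multiplying $m_\pm$ have
arguments less than $0.03$ in modulus.

For $z\leq1$ we have $\Real m_\pm^{-2}\geq0.99$ and $|m_\pm^{-2}-1|\leq z$, so
$|m_\pm-1|\leq0.51z$. Also $|\sqrt{1\pm x}-1|\leq|x|$. Replacing $m_\pm$ by $1$
changes the integrand by at most $1.02|\eta|$ for $z\geq2|\eta|$, and by at most
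$3|\eta|$ for $z\leq2|\eta|$. The total change is less than $1.15|\eta|$.

The new integrand $\Real(\sqrt{1+x}-\sqrt{1-x})$ is nonnegative, as
$\Real x>0$. For $|x|\leq1$ it is at least $\Real x-(\sqrt2-1)|x|^3$, because
the Taylor coefficients of $\sqrt{1+x}-\sqrt{1-x}$ are nonnegative and sum
to $\sqrt2$. Altogether,
$$
J\geq|\eta|(0.99\ell-0.21-1.15)\geq0.6|\eta|\ell .
$$

By part~1 of Proposition~\ref{l:label}, the left-hand side
of~\eqref{e:ratio} tends to zero. Hence
$\cos\beta\geq(0.15-o(1))|\eta|\ell$, a contradiction.
\end{proof}

\section{The size of the clusters}

In this section, we prove Proposition~\ref{l:main}. Fix a small
$\varepsilon$ as in Proposition~\ref{l:angreal}, and then $\kappa<1/10$ so that
Propositions~\ref{l:radreal} and~\ref{l:angreal} hold. Neither depends on
$k$ or $L$. We first define a locally constant integer $n$ on
$\mathcal B\cap\{|\omega|\geq C_k\}$.

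\smallskip
1. \emph{The sector $\Imag\omega<-\kappa|\omega|$.} A point of $\mathcal B$ lies within
$3/w$ of both $Z_r$ and $Z_\theta$. By Proposition~\ref{l:dr},
\eqref{e:dtheta}, and Cauchy estimates, in this sector it satisfies
\begin{equation}\label{e:small}
|\mathcal D_r|+|\mathcal D_\theta|\leq e^{-(\kappa L-C)|\omega|}.
\end{equation}
Every sequence of such points with $|\omega|\to\infty$ has an escaping
subsequence. For large $L$, both rays are good for it by
Proposition~\ref{l:compare}. By Proposition~\ref{l:label}
and~\eqref{e:expL}, the points with $|\omega|\geq C_k$ therefore lie in $\Omega$ and satisfy
\begin{equation}\label{e:n}
|\mathcal L-\pi in/2|\leq e^{-(\kappa L-C)|\omega|}
\end{equation}
for an integer $n$, which is then locally constant. The same argument
shows that for each fixed $\varepsilon_1>0$,
\begin{equation}\label{e:nsize}
|n|\leq C_k|\omega|,\qquad\text{and}\qquad
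|n|\geq|\omega|/C_k\ \text{ unless }|\zeta-1|\leq\varepsilon_1 .
\end{equation}

\smallskip
2. \emph{The sectors $|\Imag\omega|<2\kappa|\omega|$.} By
Proposition~\ref{l:radreal}, the points of $\mathcal B$ with large $|\omega|$ have
$|\zeta-\zeta_*|\leq\varepsilon+o(1)$. By Proposition~\ref{l:angreal}, they satisfy
$c=c_j(\zeta)+o(1)$ for a locally constant integer $j$, with $|j|$
comparable to $|\omega|$.

Consider the connected piece of the graph $c=c_j(\zeta)$ lying over
$$
\{|\zeta-\zeta_*|\leq2\varepsilon,\ (\operatorname{sgn}j)\Imag\zeta\geq\kappa'\},
$$
where $\kappa'>0$ is small. Since $\Imag\Phi$ is comparable to $\Imag\zeta$, the
angle $\beta$ stays in a compact subset of $(0,\pi)$ on this piece. Its points
are eigenvalues of $P_\theta$ with $|\zeta|>2$. By
Propositions~\ref{l:compare} and~\ref{l:label}, for large $|j|$ the piece lies in
$\Omega$, and $\mathcal L$ takes a constant value $\pi in(j)/2$ on it, with $|n(j)|$
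comparable to $|j|$. We put $n=n(j)$. Then~\eqref{e:nsize} holds here too.

The two definitions agree where the sectors overlap. Indeed, such a point
of $\mathcal B$ lies over the set above if $\kappa'$ is small enough. Goodness is an
open condition, so $\mathcal L$ is holomorphic and $O(|c|)$ when $c$ varies in
a disc of radius comparable to $|c|$, with $\zeta$ fixed. Thus
$\partial_c\mathcal L=O(1)$, and $\mathcal L=\pi in(j)/2+o(1)$ at our point.

\smallskip
3. \emph{The direction $\zeta=1$.} For $\zeta_0=1$ both rays are good for every
$\beta_0$, because $(1-1/y)m^2=-1/(y(1+\alpha y))$ is negative only for real $y$.
Choose $\varepsilon_1$ so small that both rays are good for
$|\zeta_0-1|\leq3\varepsilon_1$ and $\sin\beta_0\geq\kappa/4$, and that $\Xi$ is
injective on this disc. On this set $\mathcal L/c\to\Xi(\zeta)$ uniformly.

Let $R\geq C_k$, and let $n$ be an integer with $|n|/R$ small. By Rouch\'e's
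theorem, the equation $\mathcal L=\pi in/2$ has exactly one solution
$\zeta_n(\omega)$ with $|\zeta-1|<2\varepsilon_1$. It is holomorphic on
$$
\{R/2<|\omega|<4R,\ \Imag\omega<-\kappa|\omega|/2\}.
$$
Let $g_n(\omega)$ be the value of $\mathcal D_r$ at $\zeta=\zeta_n(\omega)$. Then
$|g_n|\leq e^{CR}$. At $\omega=Re^{-i\pi/4}$, the number $\delta$ is close to $1$
and $8\pi\Real c/|c|>17$. So $|g_n|\geq1$ there by Proposition~\ref{l:free}.
Part~2 of Proposition~\ref{l:complex}, applied in the variable $\omega/R$, gives
$R'\in[R,2R]$ such that
\begin{equation}\label{e:cartan}
|g_n(\omega)|\geq e^{-C_2R}\quad\text{for }|\omega|=R',\ \Imag\omega\leq-\kappa|\omega| .
\end{equation}
The constant $C_2$ depends on neither $k$ nor $L$.

Suppose that a point of $\mathcal B$ over this arc has label $n$ and
$|\zeta-1|\leq\varepsilon_1$. By~\eqref{e:n},
$|\zeta-\zeta_n(\omega)|\leq e^{-(\kappa L-C)R}$. Then~\eqref{e:small} gives
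$|g_n(\omega)|\leq e^{-(\kappa L-C)R}$. We fix $L$, independently of $k$, so large
that this contradicts~\eqref{e:cartan}.

\smallskip
4. \emph{Conclusion.} Suppose that a path in $\mathcal B$ joins $|\omega|=R_0$ to
$|\omega|=2R$, where $R_0$ and $R/R_0$ are large depending on $k$. We may assume
that $|\omega|\geq R_0$ on the path. The label is constant along it, so
$|n|\leq C_kR_0$ and $|n|/R$ is small. By~\eqref{e:nsize}, all points of the
path with $|\omega|\geq R$ have $|\zeta-1|\leq\varepsilon_1$. By step~2 they lie in the
sector $\Imag\omega<-\kappa|\omega|$. One of them has $|\omega|=R'$, which is
impossible by step~3. Since $\mathcal B$ is open, its components are path
connected. This proves Proposition~\ref{l:main}.

\section{Divergence without grouping}

In this section, we prove Theorem~\ref{t:div}. It follows from

\begin{prop}\label{l:top}
Assume that $r_0$ lies in the interior of $K$. For all $k$ and $N$, there are
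modes $q_j\in\mathcal Q_k$ with bounded $\Imag\omega$, at which $R^{q_j}$ has simple
poles, and data $(0,f_{1,j})$ as in~\eqref{e:ivp}, such that
$$
\|u_{q_j}(0)\|_{L^2}/\|f_{1,j}\|_{H^N}\to\infty .
$$
\end{prop}

Indeed, fix $k$ and an integer $T'>0$. Consider the maps taking the data to
$e^{-T'|\Imag\omega_q|}u_q(0)$, where $q$ ranges over the simple poles. By the
proposition they are not equicontinuous on the Fr\'echet space of data. By the
Banach--Steinhaus theorem, they are unbounded on a residual set. For a simple
pole $u_q(t^*)=e^{-i\omega_qt^*}u_q(0)$, so it remains to intersect these sets over
$k$ and $T'$.

\begin{proof}[Proof of Proposition~\ref{l:top}]
Let $j\to+\infty$, and let $\omega_j$ be the frequency corresponding to
$c=c_j(\zeta_*)$. It is real, because $c^2$ is an eigenvalue of a self-adjoint
problem with the positive weight $\zeta_*-y$. Since $\Phi'\neq0$, the graph
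$c=c_j(\zeta)$ defines a simple eigenvalue $\lambda_j(\omega)$ of $P_\theta$,
holomorphic for $|\omega-\omega_j|\leq\omega_j/C$. We have $\lambda_j''=O(1)$ near
$\omega_j$. As $y\leq1$, first order perturbation theory gives
$|\lambda_j'(\omega_j)|\leq2a^2b^2\omega_j+O(1)$.

Put $\omega=\omega_j+\varpi$ with $\varpi$ bounded, and $\lambda=\lambda_j(\omega)$. The
potential in~\eqref{e:schr} becomes
$$
U=b^2\omega_j^2V+\omega_j(U_0+\varpi U_1)+O(1),\qquad V=1-F(r_0)/F .
$$
Here $U_0,U_1$ are real on the real axis and converge along a subsequence.
In the limit $U_1(0)\geq2b^2(1-1/\zeta_*)>0$. Also
$b^2V=\gamma^2r_*^2+O(r_*^3)$ with $\gamma>0$. In the variable
$X=\omega_j^{1/2}r_*$ the equation converges to Weber's equation
\begin{equation}\label{e:weber}
\Psi''+(\gamma^2X^2+z)\Psi=0,\qquad z=U_0(0)+\varpi U_1(0).
\end{equation}

On the line $r_*=e^{i\phi}s$, the argument of $e^{2i\phi}V$ is
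$\phi(2+sV'/V)+O(\phi^2)\in[\phi,C\phi]$. So Proposition~\ref{l:lg} applies on this
line for $|X|\geq X_0$, with $\mathcal V=O(X_0^{-2})$. Normalize the outgoing solutions
by their values at $X=\pm e^{i\phi}X_0$. They converge, locally uniformly in $X$ and
$\varpi$, to the solutions of~\eqref{e:weber} decaying at the two ends of the line.
The Wronskian of the latter has simple zeroes at $z=-i\gamma(2n+1)$, $n\geq0$. At
such a zero both solutions are $e^{i\gamma X^2/2}$ times a polynomial of degree $n$.

Fix $n$. By Hurwitz's theorem we obtain modes $q_j$, which are simple poles, with
$z\to-i\gamma(2n+1)$. Let $\Psi_j$ be the corresponding normalized solution. The
residue of Green's function of~\eqref{e:schr} is $\Psi_j\otimes\Psi_j$ times a factor
comparable to $\omega_j^{-1/2}$.

We next show that $\Psi_j$ is large on the real axis. On
$X_1\leq X\leq\omega_j^{1/4}$, with $X_1$ large and fixed, $Q=-U/\omega_j$ satisfies
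$$
\Real Q=-\gamma^2X^2\big(1+O(X_1^{-2})+o(1)\big),\qquad
\Imag Q=\gamma(2n+1)+o(1).
$$
Hence $\Real\sqrt Q\geq n/X$, and Proposition~\ref{l:lg} applies with
$\mathcal V=O(X_1^{-2})$. The logarithmic derivative of $\Psi_j$ at $X_1$ is close to
$i\gamma X_1$, as is that of the growing solution $v_+$. It follows that
$|\Psi_j|\geq X^{n-1}/C'$ on this interval, with $C'$ independent of $j$. Thus the
$L^2$ norm of $\Psi_j$ near $r_0$ is at least $\omega_j^{n/4-1}/C'$.

Finally, take the Heaviside function for $\chi$ in~\eqref{e:uq}. For $f_0=0$ we
then have $\hat f=Gf_1$. Let $S_j$ be the normalized angular eigenfunction of $q_j$.
Choose $\chi_6\in C_0^\infty(\mathbb R)$ whose integral against $\lim\Psi_j$ is
nonzero, and put $f_{1,j}=G^{-1}\chi_6(X)S_j$. By ellipticity of $P_\theta$, we have
$\|f_{1,j}\|_{H^N}=O(\omega_j^N)$. The pairing of $\chi_6(X)$ with $\Psi_j$ in $r_*$ is
comparable to $\omega_j^{-1/2}$, so
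$$
\|u_{q_j}(0)\|_{L^2}\geq\omega_j^{n/4-2}/C' .
$$
It remains to take $n>4N+8$.
\end{proof}

\end{document}
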